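\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.3cm,vmargin=3.3cm]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title{Pseudo-rotations of products of spheres and Steenrod powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a Hamiltonian diffeomorphism of the monotone product of $n$ two-spheres has finitely many periodic points, then it has an iterate with the fixed point data of a product of irrational rotations: the mean indices and the graded local Floer homologies of the two maps agree in all periods. No non-degeneracy is assumed. Hence every Hamiltonian diffeomorphism of $(S^2)^n$ has at least $n+1$ periodic orbits, although the same bound for fixed points is known to fail. The proof combines the quantum Steenrod square with the quantum Steenrod powers at large primes.
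\end{abstract}

\maketitle

\section{Introduction}

This paper determines the fixed point data of Hamiltonian diffeomorphisms of $(S^2)^n$ with finitely many periodic points. For $n=1$ the answer goes back to Franks \cite{Franks}: such a map has exactly two periodic points, and its differentials there have the eigenvalues of an irrational rotation.

In higher dimensions, work on these maps, the pseudo-rotations, has been guided by two questions. The first asks which manifolds carry them. Shelukhin \cite{S-PRQS, S-PRQSR} and \c{C}ineli, Ginzburg and G\"urel \cite{CGG} showed that a pseudo-rotation of a monotone manifold forces the quantum Steenrod square of the point class to be deformed. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} extended this to all primes and all closed symplectic manifolds.

The second asks whether pseudo-rotations, where they do exist, resemble true rotations. The results of Shelukhin \cite{S-HZ} and of Bai and Xu \cite{BX-toric} on the Hofer--Zehnder conjecture show that on a toric manifold the homological count of their fixed points is that of a rotation. Ginzburg and G\"urel \cite{GG-PR, GG-vs} studied $\mathbb{C}P^n$ in detail. They conjectured that the actions and the linearized flows at the fixed points are those of a true rotation, and proved this in several cases, notably for most strongly non-degenerate pseudo-rotations of $\mathbb{C}P^2.$ Their arguments use the large minimal Chern number of $\mathbb{C}P^n,$ which leaves room for only one Floer generator in each degree.

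We treat the second question with the tools that were developed for the first. On $(S^2)^n$ the minimal Chern number is $2,$ and there are $2^{n-1}$ generators in every other degree, so the grading says very little. On the other hand, all quantum Steenrod operations can be computed, and they turn out to determine the fixed point data.

One consequence concerns the degenerate Arnold conjecture, which predicts at least $n+1$ fixed points on $(S^2)^n.$ Jiao \cite{Jiao} recently constructed a smooth Hamiltonian diffeomorphism of the monotone $S^2\times S^2$ with only two fixed points (see also \cite{JiaoYuan}). We show that the predicted bound is correct for periodic orbits.

\section{Setup and main results}

Throughout, $M=(S^2)^n$ and each sphere has area $4,$ so that $[\om]=2c_1(TM).$ Every Hamiltonian diffeomorphism $\phi$ comes with a lift to the universal cover of $\Ham(M,\om),$ and its iterates come with the iterated lifts. A capped fixed point $\ol x$ has an action $\cA(\ol x),$ a mean index $\Delta(\ol x)$ and, if it is isolated, a local Floer homology $HF^{\loc}_*(\phi,\ol x).$ The latter is graded by the Conley--Zehnder index, with a maximum of a small Morse function in degree $n.$ Recapping shifts the action, the mean index and the grading by the same multiple of $4.$ We call $x$ \emph{essential} if its local Floer homology is non-zero over some field.

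For $a\in\R,$ $j\in\Z$ and a field $\bK,$ put
\[ N_{a,j}(\phi;\bK)=\sum_{\Delta(\ol x)=a}\dim HF^{\loc}_j(\phi,\ol x;\bK),\]
where cappings of a fixed point with the same mean index are identified.

Let $h_i:M\to[-2,2]$ be the height function of the $i$-th sphere, which generates a full turn in time one. For $\theta\in\R^n$ let $R_\theta$ be the time-one map of $\sum\theta_ih_i.$ Its poles $x_I$ are indexed by the sets $I\subset\{1,\dots,n\}$ of coordinates in which the height is minimal. Put $\eps_i=-1$ for $i\in I$ and $\eps_i=1$ otherwise. If no $\theta_i$ is an integer, then for the constant cappings
\begin{equation}\label{eq: rotation}
\cA(x_I)=\Delta(x_I)=2\sum\eps_i\theta_i,\qquad CZ(x_I)=\sum\eps_i(2\lfloor\theta_i\rfloor+1).
\end{equation}

\begin{thm}\label{thm: main}
Let $\phi\in\Ham(M,\om)$ have finitely many periodic points. Then there are an integer $d\geq1$ and irrational numbers $\theta_1,\dots,\theta_n$ such that
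\[ N_{a,j}(\phi^{dk};\bK)=N_{a,j}(R_\theta^k;\bK)\]
for all $k\geq1,$ $a\in\R,$ $j\in\Z,$ and all fields $\bK.$ Moreover, $\cA-\Delta$ takes the same value at all essential fixed points of $\phi^d.$
\end{thm}

\begin{cor}\label{cor: Arnold}
Every Hamiltonian diffeomorphism of $M$ has at least $n+1$ geometrically distinct periodic orbits.
\end{cor}

\begin{cor}\label{cor: multipliers}
In the situation of Theorem \ref{thm: main}, $\phi^d$ has at least two fixed points at which its differential has the eigenvalues $e^{\pm2\pi i\theta_1},\dots,e^{\pm2\pi i\theta_n}.$ If the $2^n$ sums $\sum_{i\in I}\theta_i$ are distinct modulo $1,$ then $\phi$ has exactly $2^n$ essential periodic points, and $d\phi^d$ has these eigenvalues at each of them. In particular all of them are then non-degenerate and elliptic.
\end{cor}

\begin{rmk}
The theorem says nothing about periodic points with trivial local Floer homology. We do not prove its analogue for other toric manifolds or for unequal areas, and we make no claim about the Chance--McDuff conjecture.
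\end{rmk}

Call $\phi$ \emph{neat} if it has finitely many periodic points, all of them are fixed, and the following group $\Gamma\subset\R/\Z$ is torsion-free. It is generated by the numbers $\Delta(\ol x)/4$ and $\arg(\lambda)/2\pi,$ where $x$ is a fixed point and $\lambda$ is an eigenvalue of $d\phi_x.$ Passing to $\phi^d$ replaces $\Gamma$ by $d\Gamma,$ so every map with finitely many periodic points has a neat iterate.

For a class $y\in HF^{\loc}_j(\phi,\ol x)$ we define its \emph{degree} and its \emph{age} by
\[ |y|=n-j,\qquad \ell(y)=|y|+\Delta(\ol x).\]
The age does not depend on the capping or on the Hamiltonian path. It lies in $[0,2n],$ because $|j-\Delta(\ol x)|\leq n$ whenever $y \neq 0.$ If $\theta\in(0,1)^n,$ the pole $x_I$ has degree $2|I|$ and age
\[ \ell_\theta(I)=2\sum_{i\notin I}\theta_i+2\sum_{i\in I}(1-\theta_i).\]
We use this notation for all $\theta\in[0,1]^n.$ Note that $\sum_I\ell_\theta(I)=n2^n.$

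Choose one capping of each fixed point of $\phi^k$ and a homogeneous basis of its local Floer homology. We call these classes the \emph{generators} of $\phi^k.$ By Proposition \ref{prop: minimal} below, if $\phi$ is neat there are $2^n$ of them, and their degrees and ages do not depend on the field.

Theorem \ref{thm: main} is obtained by combining two results. The first is proved in characteristic $2.$

\begin{thm}\label{thm: square}
Let $\phi$ be neat and $\delta>0.$ Suppose that all eigenvalues of $d\phi^k$ at the fixed points satisfy $|\arg\lambda|\leq\pi\delta/n.$ Then $\phi^k$ has a generator of age at most $\delta.$
\end{thm}

The second is proved in large characteristic. It says that one generator of small age in period $pk$ controls all generators in period $k.$

\begin{thm}\label{thm: power}
Let $\phi$ be neat, let $\delta=2^{-n-2},$ and let $p>n2^{n+2}$ be a prime. Suppose that $\phi^{pk}$ has a generator of age at most $\delta.$ Then there are $\theta\in[0,1]^n$ and a labelling $y_I$ of the generators of $\phi^k$ such that
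\[ |y_I|\equiv 2|I| \pmod 4,\qquad |\ell(y_I)-\ell_\theta(I)|\leq 1/p.\]
\end{thm}

By Vinogradov's equidistribution theorem, for each $k$ Theorem \ref{thm: square} applies in period $pk$ for infinitely many primes $p.$ Theorem \ref{thm: main} will follow by letting $p\to\infty$ in Theorem \ref{thm: power}.

\section{Preliminaries}

We use the homological conventions of \cite{S-PRQS}. We refer to \cite{Seidel, SZ, S-HZ, BSWX} for equivariant Floer homology, and to \cite{GG-local, Cineli} for local Floer homology and its product.

\subsection{Coefficients and spectral invariants}

Fix a prime $p$ and let
\[R=\F_p[H_2(M;\Z)]=\F_p[q_1^{\pm1},\dots,q_n^{\pm1}],\qquad |q_i|=4.\]
Multiplication by $q_i$ lowers the action by $4.$ It is important that the $q_i$ are independent: every curve is counted with its class in $H_2(M;\Z).$ Several of the results that we cite are stated with $q_1=\dots=q_n.$ Their proofs are unchanged, since the moduli spaces are the same and classes add under gluing. Such coefficients are used in \cite{SW} and, in the form of bulk deformations by divisors, in \cite{BX-toric}.

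Graded by codimension, the quantum homology of $M$ is
\[ V=R[\xi_1,\dots,\xi_n]/(\xi_i^2-q_i)=\F_p[\xi_1^{\pm1},\dots,\xi_n^{\pm1}],\qquad|\xi_i|=2.\]
The products $\xi_I=\prod_{i\in I}\xi_i$ are the usual basis of the homology of $M,$ and they form an $R$-basis of $V.$ The ring $V$ is a domain, and its units are the monomials with non-zero coefficient.

Let $c(y,\psi)$ be the spectral invariant of $y\in V.$ It satisfies the triangle inequality $c(yy',\psi\psi')\leq c(y,\psi)+c(y',\psi').$ For homogeneous $y$ we have $c(y,\mathrm{id})\leq2n-|y|.$ If $\psi$ has isolated fixed points and $y\neq0,$ the Lusternik--Schnirelmann inequality \cite[Proposition 6.2]{GG-ai} gives
\begin{equation}\label{eq: LS}
c(\xi_iy,\psi)<c(y,\psi).
\end{equation}

For such $\psi,$ homological perturbation replaces the filtered Floer complex by a complex $C(\psi)$ that is freely generated over $R$ by the generators of $\psi,$ and whose differential strictly lowers the action \cite{S-PRQS, S-HZ}. The next statement is Shelukhin's argument for the Hofer--Zehnder conjecture, applied with our coefficients.

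\begin{prop}\label{prop: minimal}
Let $\phi$ be neat. For all $p$ and $k$ the differential of $C(\phi^k)$ vanishes. There are $2^n$ generators, all of even degree, and the graded dimensions of the local Floer homologies do not depend on the field. Moreover $\cA-\Delta$ takes the same value at all essential fixed points of $\phi.$
\end{prop}

\begin{proof}
Invert all non-zero homogeneous elements of $R.$ Then $V$ becomes a graded field. As in \cite{EP}, Poincar\'e duality gives $c(1,\psi^{-1})=-c(b,\psi)$ for some non-zero $b$ of degree $2n.$ Since $c(1,\psi)\leq c(b,\psi)+c(b^{-1},\mathrm{id}),$ the spectral norm of every $\psi$ is at most $4n.$ By \cite{KS} the same bound holds for the length of every finite bar of $\psi.$

Since $\Gamma$ is torsion-free, no eigenvalue other than $1$ is a root of unity. By \cite[Theorem 1.1]{GG-local} the local Floer homology of $\phi^k$ at a fixed point is therefore independent of $k,$ up to a shift of degree. Thus the total length $\beta_{\rm tot}(\phi^k)$ of the finite bars is bounded in $k.$ In characteristic $p$ one has $\beta_{\rm tot}(\phi^{pk})\geq p\,\beta_{\rm tot}(\phi^k)$ by \cite{S-HZ}. Hence there are no finite bars, the differential vanishes, and $C(\phi^k)\cong V.$ Over $\Q$ the total rank of the local Floer homologies is at least $2^n,$ so independence of the field follows from the universal coefficient theorem.

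For non-zero homogeneous $y,y',$ the triangle inequality applied to $y=(y/y')y'$ gives
\[|y|+c(y,\phi^k)\leq|y'|+c(y',\phi^k)+2n.\]
If $y$ is a generator at the fixed point $x,$ then $|y|+c(y,\phi^k)=\ell(y)+k(\cA-\Delta)(x).$ Since ages are bounded, the last claim follows as $k\to\infty.$
\end{proof}

From now on $\phi$ is neat, and we add a constant to its Hamiltonian so that $\cA=\Delta$ at all essential fixed points. The generators $y_1,\dots,y_{2^n}$ of $\phi^k$ form an $R$-basis of $V,$ through the PSS isomorphism. For a non-zero homogeneous $y=\sum r_jy_j$ put
\begin{equation}\label{eq: ell}
\ell_k(y)=|y|+c(y,\phi^k)=\max\{\ell(y_j)\,:\,r_j\neq0\}.
\end{equation}

\subsection{Quantum Steenrod operations}

Let $u$ be the generator of $H^2(B\Z/p;\F_p).$ The even part of the equivariant quantum homology is $\cM=V[u].$ It is the tensor product over $\F_p[u]$ of the corresponding modules $\cM_i$ for the $n$ spheres. The quantum connection consists of the commuting operators
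\[\nabla_i=u\partial_i+\xi_i,\]
where $\partial_i=q_i\,\partial/\partial q_i$ acts on the coefficients in the basis $\xi_I.$ We write $\nabla_I=\prod_{i\in I}\nabla_i,$ so that $\xi_I=\nabla_I1.$ The $p$-curvature operators
\[\Psi_i=\nabla_i^p-u^{p-1}\nabla_i=\prod_{j=0}^{p-1}(\nabla_i-ju)\]
are $R[u]$-linear, because $\nabla_iq_i=q_i(\nabla_i+u).$

Consider one factor and drop the index $i.$ For $a\geq0$ let $f_a=\prod_{j=0}^{a-1}(\nabla-ju)\,1.$ From $\nabla^21=q$ we get
\begin{equation}\label{eq: ladder}
f_{a+1}=(\nabla-au)f_a,\qquad f_a=q^{-1}\nabla f_{a+1},\qquad f_{a+p}=\Psi f_a.
\end{equation}
In particular $f_{a+2}=qf_a-(a+1)uf_{a+1},$ so that $f_a,\nabla f_a$ is a basis for every $a.$ By induction $\prod_{j<a}(\nabla-ju)^2\,1=q^a.$ Taking $a=p,$ and using that $\Psi$ commutes with $\nabla,$ we find the first of the identities
\begin{equation}\label{eq: Psi}
\Psi^2=q^p,\qquad \Psi1=-u^{p-1}\xi+(\text{terms divisible by }q).
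\end{equation}
The second one is obtained by setting $q=0.$ By homogeneity, its omitted terms have degree at most $p-2$ in $u.$

Seidel and Wilkins \cite{SW} attach to $y\in V$ an $R[u]$-linear operator $Q\Sigma_y$ of degree $p|y|.$ It commutes with all $\nabla_i,$ and the quantum Steenrod power of $y$ is $P(y)=Q\Sigma_y(1).$ The map $y\mapsto Q\Sigma_y$ is a ring homomorphism sending $q_i$ to $q_i^p.$ The classical term of $Q\Sigma_{\xi_i}$ is the cup product with $-u^{p-1}\xi_i.$ The following is a simple case of the known relation between these operators and $p$-curvature (compare \cite{PS}).

\begin{lma}\label{lma: QSigma}
$Q\Sigma_{\xi_i}=\Psi_i.$ Hence $Q\Sigma_y=y(\Psi_1,\dots,\Psi_n)$ for every Laurent polynomial $y\in V.$
\end{lma}

\begin{proof}
The difference $E=Q\Sigma_{\xi_i}-\Psi_i$ commutes with all $\nabla_j$ and has no classical term. Suppose that $q^AE_A$ is a non-zero term of $E$ with $c_1(A)>0$ minimal. Then $A_juE_A+[\xi_j\cup,E_A]=0$ for all $j.$ Cup product with $\xi_j$ is nilpotent, so $p$ divides each $A_j,$ and $E_A$ commutes with all cup products. Thus $E_A$ is the cup product with $E_A(1).$ This class has degree $2p-|q^A|\leq-2p,$ so it vanishes, a contradiction.
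\end{proof}

\subsection{The equivariant filtration}

Let $\wh R$ be the ring of series $\sum g_Aq^A$ with $g_A\in\F_p[u^{\pm1}]$ and with finitely many non-zero terms below each value of $|q^A|.$ Let $\nu$ be the valuation given by the least $|q^A|$ that occurs. Fix $k.$ Let $y_j$ and $y'_j$ be the generators of $\phi^k$ and $\phi^{pk},$ with actions $a_j$ and $a'_j.$ We use equivariant Floer theory in the following form.

\begin{prop}\label{prop: equivariant}
There is a homogeneous $R[u]$-basis $e_j$ of $\cM$ with $e_j\equiv y'_j$ modulo $u$ and with the following property. Define a filtration on $\cM\otimes\wh R$ by
\[\wh c\,\Big(\sum g_je_j\Big)=\max_j\big(a'_j-\nu(g_j)\big).\]
Then the $P(y_j)$ form a basis of $\cM\otimes\wh R,$ and
\begin{equation}\label{eq: orthogonal}
\wh c\,\Big(\sum g_jP(y_j)\Big)=\max_j\big(pa_j-\nu(g_j)\big).
\end{equation}
\end{prop}

\begin{proof}
This collects known results, and for $p=2$ it is the setting of \cite{S-PRQS}. The $\Z/p$-equivariant complex of $\phi^{pk}$ has a filtered model on $C(\phi^{pk})\otimes H^*(B\Z/p;\F_p)$ \cite{S-HZ, BSWX}. The equivariant PSS isomorphism, which reduces to the usual one, identifies its homology with equivariant quantum homology. By Proposition \ref{prop: minimal} the ranks agree, so the differential of the model vanishes. The PSS map and its inverse preserve degrees and shift the action by a bounded amount. Hence their matrix entries are polynomial in $u.$ Let $e_j$ be the class of $y'_j\otimes1.$

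The equivariant pair-of-pants product sends $y_j^{\otimes p}$ to a chain of action at most $pa_j.$ Under PSS this chain corresponds to $P(y_j)$: see \cite{Wilkins} for $p=2$ and \cite{BX-found, BSWX} in general. Its part of action $pa_j$ is the local equivariant product, and the local product is an isomorphism after inverting $u$ \cite{Seidel, SZ, S-HZ}. Every capped fixed point of $\phi^{pk}$ is a recapping of an iterated one. So the leading terms of the $P(y_j)$ form a basis of the associated graded module, which proves \eqref{eq: orthogonal}.
\end{proof}

For a non-zero homogeneous $w=\sum g_je_j\in\cM$ put
\begin{equation}\label{eq: ell hat}
\wh\ell(w)=|w|+\wh c(w)=\max\{\ell(y'_j)+2\deg_ug_j\,:\,g_j\neq0\}.
\end{equation}
Both $\ell_k$ and $\wh\ell$ are invariant under multiplication by units of $R.$ We set $\wh\ell(0)=-\infty.$

\begin{lma}\label{lma: nabla}
For homogeneous $y\in V$ and $w\in\cM$ we have
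\[\wh\ell(P(y))=p\,\ell_k(y),\qquad \wh\ell(\nabla_iw)\leq\wh\ell(w)+2.\]
\end{lma}

\begin{proof}
The equality follows from \eqref{eq: orthogonal}, since $P(\sum r_jy_j)=\sum r_j^pP(y_j).$ By \eqref{eq: Psi} we can write $\nabla_i1=\xi_i=g\cdot1+g'\,\Psi_i1$ with $g,g'\in\F_p[u^{\pm1}][[q_i]].$ Applying $Q\Sigma_y$ gives
\[\nabla_iP(y)=g\,P(y)+g'\,P(\xi_iy).\]
By \eqref{eq: LS} it follows that $\wh c(\nabla_iP(y))\leq\wh c(P(y)).$ Now expand $w$ in the basis $P(y_j).$ The Leibniz rule and \eqref{eq: orthogonal} give $\wh c(\nabla_iw)\leq\wh c(w).$
\end{proof}

\begin{lma}\label{lma: volume}
For every $k,$ the ages of the generators of $\phi^k$ add up to $n2^n.$
\end{lma}

\begin{proof}
The determinant of the basis $y_j$ with respect to the basis $\xi_I$ is a unit of $R$ of degree $D=\sum|y_j|-n2^n.$ That of the basis $e_j$ is a unit of $R[u],$ hence of $R,$ of degree $D'=\sum|y'_j|-n2^n.$ By \eqref{eq: Psi} the determinant of the $P(\xi_I)$ has valuation $0.$ So the determinant of the $P(y_j)$ with respect to the $e_j$ has valuation $pD-D'.$ By Proposition \ref{prop: equivariant} this valuation is also $\sum a'_j-p\sum a_j.$ Hence
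\[\sum\ell(y'_j)-n2^n=p\Big(\sum\ell(y_j)-n2^n\Big).\]
Iterating this identity and using that ages are bounded, we see that both sides vanish.
\end{proof}

\begin{lma}\label{lma: matching}
Let $w_I$ be a homogeneous $R$-basis of $V.$ Suppose that $\ell_k(w_I)\leq t_I+\eta,$ where $\sum t_I=n2^n$ and $\eta\geq0.$ Then the generators of $\phi^k$ can be labelled so that $|y_I|\equiv|w_I|$ modulo $4$ and
\[ t_I-2^n\eta\leq\ell(y_I)\leq\ell_k(w_I)\leq t_I+\eta.\]
\end{lma}

\begin{proof}
The transition matrix has non-zero determinant. So there is a labelling for which $y_I$ occurs in $w_I$ with non-zero coefficient for each $I.$ This gives the congruence and, by \eqref{eq: ell}, the middle inequality. The first inequality then follows from Lemma \ref{lma: volume}.
\end{proof}

\subsection{Squares in local Floer homology}

Let $\psi$ be a symplectic germ at an isolated fixed point $0\in\R^{2n},$ and suppose that $\Phi=d\psi_0$ has no negative real eigenvalue. Then $\psi$ has a midpoint generating function: there is a germ $f,$ with $f(0)=0$ and with an isolated critical point at $0,$ such that
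\[ w=\psi(z)\iff w-z=X_f\big((z+w)/2\big).\]
The linearization of $X_f$ is $2(\Phi-1)(\Phi+1)^{-1},$ which has no real eigenvalue of absolute value at least $2.$ So $sf$ generates a germ $\psi_s$ for each $s\in[0,1].$ Along this path, the eigenvalues that end on the unit circle move along it monotonically from $1$ and never reach $-1.$ The others stay off the circle and off the negative axis. Therefore
\begin{equation}\label{eq: small mean index}
|\Delta(\{\psi_s\})|\leq\frac n\pi\max|\arg\lambda|,
\end{equation}
where $\lambda$ runs over the eigenvalues of $\Phi.$

In the non-degenerate case the next lemma is an index computation, of the kind used in \cite{CGG}. In general it is a version of the fact that cup products vanish at an isolated critical point. A related nilpotency statement is proved in \cite{Cineli}.

\begin{lma}\label{lma: local}
Let $y\in HF^{\loc}_j(\psi),$ graded by means of the path $\{\psi_s\}.$ If the local pair-of-pants product $y*y\in HF^{\loc}(\psi^2)$ is non-zero, then $j=n.$ In particular $\ell(y)=\Delta(\{\psi_s\}).$
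\end{lma}

\begin{proof}
The local product $HF^{\loc}(\chi)\otimes HF^{\loc}(\psi)\to HF^{\loc}(\chi\psi)$ is invariant under deformations of $\chi$ during which $0$ remains a uniformly isolated fixed point of $\chi$ and of $\chi\psi.$ We deform $\chi=\psi$ to the time-$s$ map $\varphi^s_f$ of $f,$ for a small $s>0.$

First take $\chi=\psi_s$ with $0<s\leq1.$ Its fixed points are the critical points of $f.$ Suppose that $w=\psi(z)$ and $z=\psi_s(w),$ and put $m=(z+w)/2.$ Then $w-z=X_f(m)$ and $z-w=sX_f(m).$ So $X_f(m)=0$ and $z=w=m=0.$

Next fix a small $s$ and take $\chi=\varphi_f^{\tau s}\psi_{(1-\tau)s}$ with $0\leq\tau\leq1.$ Then
\[\chi(w)-w=sX_f(w)+O(s^2|X_f(w)|),\]
so $\chi$ fixes only $0.$ Suppose that $w=\psi(z)$ and $z=\chi(w).$ Since $|w-m|=|X_f(m)|/2,$ we have $|X_f(w)|\leq C|X_f(m)|.$ Thus $|X_f(m)|=|z-w|\leq C's|X_f(m)|,$ and again $z=0.$

We may therefore regard the first factor $y$ as a class $\alpha$ of degree $j+n$ in the local Morse homology of $f.$ This homology vanishes in degrees above $2n.$ So it suffices to show that $\alpha*HF^{\loc}(\psi)=0$ when $j+n<2n.$

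Represent $\alpha$ by a chain in $\{f\leq0\},$ lying in a small ball $B,$ whose boundary lies in $\{f<0\}.$ Choose a smaller ball $B'$ around $0$ that misses this boundary. Lower $f$ outside a neighbourhood of $0$ so that it becomes negative on $B\setminus B'.$ This shell is homotopy equivalent to $S^{2n-1}$ and $j+n<2n,$ so the boundary can be filled inside the shell. If $j+n=0,$ we subtract a point of the shell instead. Now embed $B$ in a symplectic torus and extend the function to $\til f,$ in such a way that $0$ is an isolated critical value with the origin as its only critical point. We have lifted $\alpha$ to a cycle $\til\alpha$ in $\{\til f\leq0\}$ that is null-homologous in the torus.

Extend the path $\{\psi_s\}$ to the flow of a Hamiltonian $G$ on the torus, for which the origin has action $0.$ After a perturbation away from the origin, all other contractible orbits of $G$ have action outside $[-2\kappa,2\kappa]$ for some $\kappa>0.$ For small $s$ the same holds for $s\til f\#G,$ and the filtered Floer homology of $s\til f$ is its filtered Morse homology. For $0<\eps\ll s\ll\kappa,$ consider the products
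\[HF^{(a,b)}(s\til f)\otimes HF^{(-\kappa,\eps/2)}(G)\to HF^{(a+\eps/2,\,b+\eps/2)}(s\til f\#G),\]
where $(a,b)$ is $(-\eps,\eps),$ $(-\kappa/2,\eps)$ or $(-\kappa/2,\kappa/2).$ In all three cases the second factor is $HF^{\loc}(\psi)$ and the target is $HF^{\loc}(\varphi^s_f\psi).$ The first window gives the local product. The class $\til\alpha$ lives in the second window. It maps to $\alpha$ in the first window and to zero in the third. By naturality, multiplication by $\alpha$ is zero.
\end{proof}

\section{Proof of Theorem \ref{thm: main}}

\begin{proof}[Proof of Theorem \ref{thm: square}]
Take $p=2.$ Let $\pi_0:\cM\to R[u]$ be the coefficient of $1$ in the basis $\xi_I.$ By Lemma \ref{lma: QSigma} we have $P(\xi_I)=\prod_{i\in I}(q_i+u\xi_i).$ Hence
\begin{equation}\label{eq: no u}
\pi_0(P(y))=y^2\in R\qquad\text{for all }y\in V.
\end{equation}
The point is that the right-hand side does not involve $u.$

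Let $y$ be a generator of $\phi^k$ of least age, and let $a$ be its action. Write $y^2=\sum r_jy'_j$ in terms of the generators of $\phi^{2k},$ and put $w=\sum r_je_j.$ Then $\wh c(w)=c(y^2,\phi^{2k}).$ The polynomial $\pi_0(w)\in R[u]$ has constant term $y^2\neq0,$ so $\nu(\pi_0(w))\leq2|y|.$

Now write $w=\sum g_jP(y_j).$ By \eqref{eq: no u}, $\pi_0(w)=\sum g_jy_j^2.$ So $\nu(g_j)+2|y_j|\leq2|y|$ for some $j,$ and \eqref{eq: orthogonal} gives
\[c(y^2,\phi^{2k})\geq2a_j-\nu(g_j)\geq2\ell(y_j)-2|y|\geq2\ell(y)-2|y|=2a.\]
On the other hand, the pair-of-pants square of $y$ represents $y^2$ and has action at most $2a.$ Its part of action $2a$ is the local square of $y,$ which is therefore non-zero.

Since $\Gamma$ is torsion-free, $d\phi^k$ has no negative eigenvalue at any fixed point. Lemma \ref{lma: local} and \eqref{eq: small mean index} now give $\ell(y)\leq\delta.$
\end{proof}

For the next two propositions let $\delta=2^{-n-2}$ and $p>n2^{n+2}.$ The first of them is where the independence of the $q_i$ is decisive.

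\begin{prop}\label{prop: monomial}
A generator $y$ of an iterate of $\phi$ with $\ell(y)\leq\delta$ is a unit of $V.$
\end{prop}

\begin{proof}
Apply Proposition \ref{prop: equivariant} to this iterate and its $p$-th power. We have $Q\Sigma_y(\xi_I)=\nabla_IP(y),$ so Lemma \ref{lma: nabla} gives $\wh\ell(Q\Sigma_y(\xi_I))\leq p\delta+2n.$ Let $G$ be the matrix of $Q\Sigma_y,$ with the basis $\xi_I$ in the source and the basis $e_j$ in the target. Ages are non-negative, so by \eqref{eq: ell hat} the entries of $G$ have degree at most
\[D=p\delta/2+n\]
in $u.$

Suppose that the Laurent polynomial $y$ is not a unit. Then it vanishes at some $\zeta\in(\ol\F_p^\times)^n.$ Let $Z$ be the set of the $2^n$ points $(\pm\zeta_1,\dots,\pm\zeta_n),$ and let $S\subset Z$ be the set where $y\neq0.$ Then $S\neq Z.$ Also $S\neq\emptyset,$ because $y$ belongs to an $R$-basis of $V$ and so is non-zero in $V/(q_i-\zeta_i^2).$ Finally $S=-S,$ because $y$ is homogeneous.

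Specialize $q_i$ to the $p$-th root of $\zeta_i^2,$ and work over the field $\ol\F_p(u).$ Before specialization $q_i^p$ is not a square, so by \eqref{eq: Psi} the operator $\Psi_i$ has trace zero on $\cM_i.$ Hence $\cM$ splits into joint eigenlines $E_z$ of the $\Psi_i,$ one for each $z\in Z.$ Let $E=\bigoplus_{z\in S}E_z$ and $K=\bigoplus_{z\notin S}E_z.$ By Lemma \ref{lma: QSigma}, $K$ is the kernel of $G.$

Let $B$ be the tensor product of the determinant forms on the $\cM_i,$ taken in the bases $1,\xi_i.$ Each $\Psi_i$ is skew for $B,$ so $E_z$ pairs only with $E_{-z}.$ Since $S=-S,$ the spaces $E$ and $K$ are orthogonal complements of each other. The rows of $G$ span the annihilator of $K,$ and the matrix of $B$ is constant. So $E$ has a basis whose coordinates in the basis $\xi_I$ are polynomials of degree at most $D.$ Let $X$ be the matrix with these columns. The projection onto $E$ along $K$ is
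\[\Pi=X(X^tBX)^{-1}X^tB.\]
By Cramer's rule its entries are quotients of polynomials, with numerators of degree at most $2|S|D\leq2^{n+1}D.$

By interpolation on $Z$ we also have $\Pi=\sum_Ic_I\prod_{i\in I}\Psi_i$ with $c_I\in\ol\F_p.$ Some $c_I$ with $I\neq\emptyset$ is non-zero, since $\emptyset\neq S\neq Z.$ By \eqref{eq: Psi}, the leading term of $\prod_{i\in I}\Psi_i1$ in $u$ is $\pm u^{(p-1)|I|}\xi_I.$ So $\Pi(1)$ is a polynomial vector of degree at least $p-1.$ We conclude that
\[p-1\leq2^{n+1}D=p/4+n2^{n+1},\]
which contradicts $p>n2^{n+2}.$
\end{proof}

Next we identify the equivariant lift of such a generator. We return to the notation of Proposition \ref{prop: equivariant} for $\phi^k$ and $\phi^{pk}.$

\begin{prop}\label{prop: tensor}
Suppose that $\ell(y'_1)\leq\delta.$ Then, up to a unit of $R,$
\[e_1=f_{m_1}\otimes\dots\otimes f_{m_n}\]
for some integers $0\leq m_i<2p.$
\end{prop}

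\begin{proof}
By Proposition \ref{prop: monomial}, after multiplying $e=e_1$ by a unit of $R$ we have $e\equiv\xi_J$ modulo $u$ for some $J.$ We first record two facts.

The elements $\xi_I\xi_J$ form a basis of $V$ with $\ell_{pk}(\xi_I\xi_J)\leq2|I|+\delta.$ By Lemma \ref{lma: matching}, every generator of $\phi^{pk}$ other than $y'_1$ has age at least $2-2^n\delta>\delta.$ So by \eqref{eq: ell hat},
\begin{equation}\label{eq: unique}
\wh\ell(w)\leq\delta\ \Longrightarrow\ w\in R\,e.
\end{equation}
Furthermore $\wh\ell(\nabla_Ie)\leq2|I|+\delta$ by Lemma \ref{lma: nabla}. By \eqref{eq: ell hat} and Lemma \ref{lma: volume}, the determinant of the $\nabla_Ie$ with respect to the $e_j$ has degree at most $2^n\delta/2<1$ in $u.$ At $u=0$ it is a unit. Hence the $\nabla_Ie$ form an $R[u]$-basis of $\cM.$

Let $\eta_i=1$ for $i\in J$ and $\eta_i=0$ otherwise, and consider the commuting operators
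\[L_i=\nabla_i^2-\eta_iu\nabla_i-q_i.\]
By \eqref{eq: ladder} they annihilate $\xi_J.$ They also map $\cM$ into $u\cM,$ since $\xi_i^2=q_i.$ Hence $L_ie\in u^2\cM.$ Lemma \ref{lma: nabla} gives $\wh\ell(u^{-2}L_ie)\leq\delta,$ so by \eqref{eq: unique}
\[L_ie=u^2c_ie,\qquad c_i\in R,\quad|c_i|=0.\]
For $j\neq i,$ compare the coefficients of $\nabla_je$ in the identity $L_jL_ie=L_iL_je.$ This gives $2u^3\partial_jc_i=0.$ Since $c_i$ has degree zero we also have $\sum_j\partial_jc_i=0.$ So all derivatives of $c_i$ vanish, and $c_i$ commutes with the connection. Thus
\begin{equation}\label{eq: Bessel}
Q_i(\nabla_i)e=q_ie,\qquad Q_i(X)=X^2-\eta_iuX-u^2c_i.
\end{equation}

Divide with remainder over $\F_p[u,c_i]$:
\[\prod_{j=0}^{p-1}(X-ju)^2=g(X)Q_i(X)+\rho(X),\qquad\deg\rho\leq1.\]
Put $X=\nabla_i$ and apply both sides to $e.$ By \eqref{eq: Psi} and \eqref{eq: Bessel},
\[q_i^pe=q_i\,g(\nabla_i+u)e+\rho(\nabla_i)e.\]
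By \eqref{eq: Bessel}, $g(\nabla_i+u)e$ is a combination of $e$ and $\nabla_ie$ with coefficients in $\F_p[u,c_i,q_i].$ Comparing the terms of degree zero in the Novikov variables gives $\rho=0.$ So $Q_i(X)=(X-\alpha_iu)(X-\beta_iu)$ with integers $0\leq\beta_i\leq\alpha_i<p.$

By \eqref{eq: ladder}, the element $e^0=\bigotimes_iq_i^{\beta_i}f_{\alpha_i-\beta_i}$ satisfies the same equations \eqref{eq: Bessel}, and the $\nabla_Ie^0$ form a basis of $\cM.$ The $R[u]$-linear automorphism $T$ with $T(\nabla_Ie^0)=\nabla_Ie$ therefore commutes with the connection. In particular it commutes with the $\Psi_i,$ so it is linear over
\[A=R[u][\Psi_1,\dots,\Psi_n]/(\Psi_i^2-q_i^p).\]
The algebra $A$ is \'etale over $R[u],$ and the joint eigenspaces of the $\Psi_i$ are lines. So $\cM$ is an invertible $A$-module, and $T$ is multiplication by a unit of $A.$ The map $\Psi_i\mapsto\xi_i^p$ identifies $A$ with $V[u].$ Hence $T$ is the product of a unit of $R$ and some of the $\Psi_i.$ Since $\Psi f_a=f_{a+p},$ the proposition follows.
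\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: power}]
Let $m_i$ be as in Proposition \ref{prop: tensor}. By \eqref{eq: ladder} and Lemma \ref{lma: nabla}, changing one index in a tensor product of the $f_a$ by one raises $\wh\ell$ by at most $2.$ So for all $b_i\geq0,$
\[\wh\ell(f_{b_1}\otimes\dots\otimes f_{b_n})\leq\delta+2\sum|b_i-m_i|.\]
Up to a unit of $R,$ the class $P(\xi_I)$ is such a product, with $b_i=p$ for $i\in I,$ and with either choice $b_i\in\{0,2p\}$ for $i\notin I.$ Put $\theta_i=\min(m_i,2p-m_i)/p,$ so that $|p-m_i|=p(1-\theta_i).$ Lemma \ref{lma: nabla} gives
\[\ell_k(\xi_I)\leq\ell_\theta(I)+\delta/p.\]
Now Lemma \ref{lma: matching} yields a labelling with $|y_I|\equiv2|I|$ modulo $4$ and
\begin{equation}\label{eq: final}
\ell_\theta(I)-1/p\leq\ell(y_I)\leq\ell_k(\xi_I)\leq\ell_\theta(I)+1/p.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
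Replace $\phi$ by a neat iterate. The statement about actions is part of Proposition \ref{prop: minimal}.

Fix $k.$ The group $\Gamma$ is free abelian. Lifts of the elements of a basis are rationally independent together with $1.$ By Vinogradov's theorem and Weyl's criterion, there are infinitely many primes $p$ for which $pk$ times each basis element is as close to $0$ in $\R/\Z$ as we like. For these primes, Theorem \ref{thm: square} gives a generator of $\phi^{pk}$ of age at most $2^{-n-2}.$ Hence \eqref{eq: final} holds for infinitely many $p,$ with $\theta$ and the labelling depending on $p.$

The degrees and ages of the generators of $\phi^k$ do not depend on $p.$ Passing to a subsequence, we obtain $\theta(k)\in[0,1]^n$ and a labelling such that
\[|y_I|\equiv2|I|\pmod4,\qquad\ell(y_I)=\ell_{\theta(k)}(I).\]
In each characteristic, $\ell_k(\xi_I)$ is one of these finitely many ages. So $\ell_k(\xi_I)=\ell_{\theta(k)}(I)$ for all large $p$ in the subsequence. Applying \eqref{eq: LS} to $y=1$ and to $y=\xi_i$ gives $|\ell_k(\xi_i)-\ell_k(1)|<2,$ that is, $0<\theta_i(k)<1.$ The degree modulo $4$ and the age of a generator determine its Conley--Zehnder degree and its mean index up to recapping. Therefore
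\[N_{a,j}(\phi^k;\bK)=N_{a,j}(R_{\theta(k)};\bK)\qquad\text{for all }a,j,\bK.\]

It remains to compare $\theta(k)$ with $k\theta,$ where $\theta=\theta(1).$ By \eqref{eq: rotation}, $4\theta_i(k)$ is a difference of mean indices. So $\theta_i(k)$ is a non-zero element of $\Gamma,$ and in particular it is irrational. Sum the classes $[\Delta/4]$ of the generators of $\phi^k$ in the group ring $\Z[\Gamma].$ The mean index is homogeneous under iteration, and the total ranks of the local Floer homologies do not depend on $k.$ Computing the sum in two ways, we find that
\[\prod_i\big(1+[\theta_i(k)]\big)\quad\text{and}\quad\prod_i\big(1+[k\theta_i]\big)\]
agree up to multiplication by an element of $\Gamma.$

Choose a translation-invariant total order on $\Gamma.$ A product $\prod(1+[\gamma_i])$ with all $\gamma_i>0$ determines the $\gamma_i$: its least positive exponent is the least $\gamma_i,$ and the corresponding factor can be cancelled in the domain $\Z[\Gamma].$ So $\theta(k)$ and $k\theta$ agree modulo $\Z^n,$ up to a permutation and changes of sign. By \eqref{eq: rotation}, permutations and changes of sign do not affect the numbers $N_{a,j}$ of a rotation. Adding an integer vector either preserves them or shifts both $a$ and $j$ by $2.$ Such a shift is impossible here, because $\Delta/4\in\Gamma$ for both rotations and $1/2\notin\Gamma.$ This finishes the proof.
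\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor: Arnold} and \ref{cor: multipliers}]
We may assume that $\phi$ has finitely many periodic points. Let $\phi^d$ be the neat iterate used above. Order $\Gamma,$ and choose signs so that $\gamma_i=\pm\theta_i$ is positive. Up to a translation, the numbers $\Delta(x_I)/4\in\Gamma$ are the subset sums of the $\gamma_i.$ Among these are the $n+1$ distinct elements
\[0<\gamma_1<\gamma_1+\gamma_2<\dots<\gamma_1+\dots+\gamma_n.\]
The mean index of $\phi^d$ modulo $4$ is constant along each orbit of $\phi.$ This proves Corollary \ref{cor: Arnold}.

Now let $x_I$ be a pole whose mean index modulo $4$ is shared with no other pole. This holds for the smallest and the largest subset sum, and for all poles if the subset sums are distinct. No two of the angles $\eps_i\theta_i$ at $x_I$ add up to zero in $\Gamma,$ since changing both signs would give another pole with the same mean index. By Theorem \ref{thm: main}, $x_I$ corresponds to a single essential fixed point $x$ of $\phi^d.$ For every $k,$ the local Floer homology of $\phi^{dk}$ at $x$ has rank one and lies in degree
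\[k\Delta+\sum_i\sigma(k\eps_i\theta_i),\qquad\sigma(t)=1-2\{t\}.\]
By \cite{GG-local}, this degree changes under iteration as the Conley--Zehnder index of the non-degenerate part of the linearized flow does. So it also equals
\[k\Delta+\mathrm{const}+\sum_l\sigma(k\vartheta_l),\]
where $e^{\pm2\pi i\vartheta_l}$ are the eigenvalues of $d\phi^d_x$ on the unit circle other than $1,$ and the sign of $\vartheta_l$ is fixed by the Krein type.

The function $\sigma$ is odd on irrational numbers. The sequences $k\mapsto\sigma(k\gamma),$ for positive $\gamma\in\Gamma,$ are linearly independent modulo constants. Indeed, given a relation, average it against $e^{-2\pi ik\gamma}$ for the least $\gamma$ that occurs. By Weyl's theorem only the term $\sigma(k\gamma)$ contributes, and its contribution is non-zero. As the $\eps_i\theta_i$ do not cancel among themselves, each of them occurs among the $\vartheta_l,$ with at least its multiplicity. There are at most $n$ of the $\vartheta_l,$ so this accounts for all eigenvalues of $d\phi^d_x.$
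\end{proof}

\begin{thebibliography}{99}

\bibitem{BSWX} S. Bai, E. Shelukhin, N. Wilkins, and G. Xu. Quantum Steenrod powers and Hamiltonian maps. arXiv:2607.25960.

\bibitem{BX-toric} S. Bai and G. Xu. Franks' dichotomy for toric manifolds, Hofer--Zehnder conjecture, and gauged linear sigma model. arXiv:2309.07991.

\bibitem{BX-found} S. Bai and G. Xu. Integral Hamiltonian Floer theory: Foundations. arXiv:2606.15847.

\bibitem{Cineli} E. \c{C}ineli. Conley conjecture and local Floer homology. \emph{Arch. Math.} 111, 2018.

\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg, and B. Z. G\"urel. From pseudo-rotations to holomorphic curves via quantum Steenrod squares. arXiv:1909.11967.

\bibitem{EP} M. Entov and L. Polterovich. Calabi quasimorphism and quantum homology. \emph{Int. Math. Res. Not.}, 2003.

\bibitem{Franks} J. Franks. Geodesics on $S^2$ and periodic points of annulus homeomorphisms. \emph{Invent. Math.} 108, 1992.

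\bibitem{GG-ai} V. L. Ginzburg and B. Z. G\"urel. Action and index spectra and periodic orbits in Hamiltonian dynamics. \emph{Geom. Topol.} 13, 2009.

\bibitem{GG-local} V. L. Ginzburg and B. Z. G\"urel. Local Floer homology and the action gap. \emph{J. Symplectic Geom.} 8, 2010.

\bibitem{GG-PR} V. L. Ginzburg and B. Z. G\"urel. Hamiltonian pseudo-rotations of projective spaces. \emph{Invent. Math.} 214, 2018.

\bibitem{GG-vs} V. L. Ginzburg and B. Z. G\"urel. Pseudo-rotations vs.\ rotations. arXiv:1812.05782.

\bibitem{Jiao} H. Jiao. A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2.$ arXiv:2609.33626.

\bibitem{JiaoYuan} H. Jiao and H. Yuan. Hamiltonian diffeomorphisms with one or two fixed points. arXiv:2612.09909.

\bibitem{KS} A. Kislev and E. Shelukhin. Bounds on spectral norms and barcodes. \emph{Geom. Topol.} 25, 2021.

\bibitem{PS} D. Pomerleano and P. Seidel. The quantum connection and its mod $p$ reduction. arXiv:2606.28256.

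\bibitem{Seidel} P. Seidel. The equivariant pair-of-pants product in fixed point Floer cohomology. \emph{Geom. Funct. Anal.} 25, 2015.

\bibitem{SW} P. Seidel and N. Wilkins. Covariant constancy of quantum Steenrod operations. \emph{J. Fixed Point Theory Appl.} 24, 2022.

\bibitem{S-PRQS} E. Shelukhin. Pseudo-rotations and Steenrod squares. \emph{J. Mod. Dyn.} 16, 2020.

\bibitem{S-PRQSR} E. Shelukhin. Pseudo-rotations and Steenrod squares revisited. arXiv:1909.12315.

\bibitem{S-HZ} E. Shelukhin. On the Hofer--Zehnder conjecture. \emph{Ann. of Math.} 195, 2022.

\bibitem{SZ} E. Shelukhin and J. Zhao. The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology. \emph{J. Symplectic Geom.} 19, 2021.

\bibitem{Wilkins} N. Wilkins. Quantum Steenrod squares and the equivariant pair-of-pants in symplectic cohomology. Preprint, 2018.

\end{thebibliography}

\end{document}
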